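\documentclass[onecolumn]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sat}{\mathrm{sat}}

\begin{document}
\title{Proof of Algorithmic Threshold Saturation for\\ Spatially Coupled Spin Glasses and Max-CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In many random optimization problems, the known efficient algorithms stop strictly short of the optimum. Hassani, Macris and Urbanke showed that spatial coupling leaves the optimum unchanged, and suggested that it might bring it within reach of an algorithm. We prove this for every Ising mixed $p$-spin glass of finite degree $k$, with no assumption on its replica symmetry breaking. On a ring of $L$ blocks with coupling window $w$, a bounded number of gradient evaluations attains, to any fixed accuracy, the fraction $(1-k/w)(1-w/L)$ of the ground state energy. At large constraint density, a linear time algorithm attains the same fraction of the optimal gain over a random assignment, for Max-$k$-SAT and every other Boolean constraint satisfaction problem with random signs. The proof rests on one observation: the potential threshold of incremental message passing is the Parisi ground state energy.
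\end{abstract}

\section{Introduction}
Mean-field spin glasses are the basic models of random optimization. Their ground state energy $\sP$ is given by the Parisi formula \cite{guerra,talagrand,panchenko,AC17}. The same formula governs the optimum of random constraint satisfaction problems (CSPs), such as Max-$k$-SAT and Max-$k$-XORSAT, at large constraint density \cite{DMS,JMSS}. Finding a near-optimal configuration is a different matter. Incremental message passing \cite{subag,montanari,AMS} reaches an energy $\mathsf{ALG}$, which for even models is the best possible among Lipschitz algorithms \cite{HS22}. When there is an overlap gap, for instance in the pure $k$-spin model with even $k\ge4$, one has $\mathsf{ALG}<\sP$ \cite{CGPR,GJ}. Sparse CSPs inherit this obstruction \cite{CGPR,JMSS}.

In coding theory, spatial coupling closes the analogous gap between iterative and optimal decoding \cite{KRU}. Hassani, Macris and Urbanke \cite{HMU} applied the construction to random CSPs. They proved that it preserves the ground state energy of $k$-SAT and colouring, and found by the cavity method that it delays clustering. This led them to the question of \emph{algorithmic threshold saturation}: can an efficient algorithm reach the static limit on the coupled ensemble? Simple greedy algorithms provably gain from coupling, but are not known to reach this limit \cite{AHMU}. For coupled Max-XORSAT, decimation comes close to the optimum in simulations \cite{AMUV,AMV}. We know of no published proof of saturation to the ground state energy for a fixed model with $\mathsf{ALG}<\sP$.

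This paper answers the question positively for all Ising mixed $p$-spin models of finite degree $k$. The coupled model has ground state energy $\sP$, and an algorithm running in time linear in the input size gets arbitrarily close to the energy
\[
(1-k/w)(1-w/L)\,\sP .
\]
Here $L$ is the number of blocks and $w$ is the coupling window. The corresponding statement holds for every Boolean Max-CSP with random signs, in the limit of large density. Saturation at a fixed density, and in particular at the satisfiability threshold of $k$-SAT, is not proved here. The results are stated in full in Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

Our tool is the potential method \cite{YJNP}, in the form used by Barbier, Dia and Macris \cite{BDM} for the state evolution of sparse superposition codes. A seed starts a wave, and shifting a stalled profile by one block shows that the wave cannot stop while the desired state minimizes the potential. In our problem there is no signal to decode, and the wave consists of spins committing to their values. Without coupling, this process requires a pointwise inequality between two curves. With coupling, an inequality between their integrals suffices. The Lagrange multiplier of this weaker constraint is the Parisi measure.

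Several ingredients come from earlier work. Algorithms with orthogonal martingale increments are due to \cite{subag,montanari,AMS}. They were extended to multi-species spherical models in \cite{HS24} and to sparse graphs in \cite{AMS23,CHM}. The rewriting of the Parisi formula as a supremum over martingales is due to Mourrat \cite{mourrat}. Sec.~\ref{sec:parisi} proves the zero temperature inequality of this type that we need, using the control representation of \cite{AC15}. What is new is that the constraint in this supremum is a potential threshold condition, and that the supremum is therefore attained by an algorithm.

Sec.~\ref{sec:ens} defines the ensembles. Sec.~\ref{sec:se} introduces state evolution (SE) and its potential, and relates the potential threshold to the Parisi formula. Sec.~\ref{sec:prop} computes the optimum of the coupled ensembles and shows that SE tracks two algorithms. Threshold saturation is proved in Sec.~\ref{sec:proof}.

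\section{Spin glass and CSP ensembles}\label{sec:ens}
The size $N$ always tends to infinity first, with all other parameters fixed. We write w.h.p.\ for ``with probability tending to one'', and $O_P$, $o_P$ for orders of magnitude in probability.

\subsection{The underlying ensembles}
Fix a nonlinear polynomial $\xi(x)=\sum_{p=1}^k\xi_px^p$ with $\xi_p\ge0$, and put $S=\xi'(1)$. The \emph{mixed $p$-spin model} is the centred Gaussian process $H^{\rm u}_N$ on $\{\pm1\}^N$ with covariance $N\xi(\langle\sigma,\tau\rangle/N)$.

Let $\mu$ be a finitely supported nonnegative measure on $[0,1]$, and set $\gamma(s)=\mu\{q:\xi'(q)\le s\}$. Let $\Phi$ be the Cole--Hopf solution on $[0,S]\times\R$ of
\begin{equation}\label{eq:pde}
\partial_s\Phi+\tfrac12\big(\partial_x^2\Phi+\gamma(s)(\partial_x\Phi)^2\big)=0,\qquad \Phi(S,x)=|x|,
\end{equation}
and define
\[
\mathcal P(\mu)=\Phi(0,0)-\frac12\int_0^1u\,\xi''(u)\,\mu([0,u])\,du,\qquad \sP=\inf_\mu\mathcal P(\mu).
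\]
The Parisi formula \cite{guerra,talagrand,panchenko}, in its zero temperature form \cite{AC17}, states that
\begin{equation}\label{eq:parisi}
\lim_{N\to\infty}N^{-1}\E\max_\sigma H_N^{\rm u}(\sigma)=\sP .
\end{equation}
We have written \eqref{eq:pde} in the time $s=\xi'(u)$. The interval $[0,\xi'(0))$, where $\gamma=0$, accounts for the linear term of $\xi$, which is a Gaussian external field.

A \emph{Boolean CSP} is specified by a predicate $f:\{\pm1\}^k\to\{0,1\}$. We identify $f$ with its multilinear extension $\sum_{J}\hat f(J)\prod_{i\in J}x_i$ and assume that this has degree at least two. A constraint $a$ consists of $k$ variables and $k$ independent uniform signs $\epsilon_i$. Its value is $f_a(x_1,\dots,x_k)=f(\epsilon_1x_1,\dots,\epsilon_kx_k)$, evaluated at the spins of its variables. A random assignment satisfies it with probability $\hat f(\emptyset)$. Whenever we discuss a CSP, we take
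\[
\xi(x)=\sum_{J\ne\emptyset}\hat f(J)^2x^{|J|}.
\]
For example, $\xi(x)=4^{-k}((1+x)^k-1)$ for $k$-SAT and $\xi(x)=x^k/4$ for $k$-XORSAT.

\subsection{The spatially coupled ensembles}
There are $L$ blocks of $N$ spins, indexed by $z\in\{1,\dots,L\}$ modulo $L$. For $w<L$, the \emph{window} $W_c$ consists of the blocks $c,\dots,c+w-1$. For $x,y\in\R^{LN}$, let $x_z$ be the restriction of $x$ to block $z$ and let $R_z(x,y)=\langle x_z,y_z\rangle/N$. For a profile $q=(q_z)$, put
\begin{equation}\label{eq:Xi}
\bar q_c=\frac1w\sum_{j=0}^{w-1}q_{c+j},\qquad \Xi(q)=\sum_{c=1}^L\xi(\bar q_c),\qquad\text{so that}\quad \partial_z\Xi(q)=\frac1w\sum_{j=0}^{w-1}\xi'(\bar q_{z-j}).
\end{equation}

The \emph{coupled spin glass} is
\[
H(x)=\sum_{c=1}^L\sum_{p=1}^k\sqrt{\frac{N\xi_p}{(wN)^p}}\sum_{i_1,\dots,i_p}G^c_{i_1\dots i_p}x_{i_1}\cdots x_{i_p}.
\]
The inner sum runs over the spins of $W_c$, and the $G^c_{i_1\dots i_p}$ are independent standard Gaussians. Thus $\E H(x)H(y)=N\,\Xi(R(x,y))$.

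The \emph{coupled CSP} of density $\alpha$ has $\lfloor\alpha N\rfloor$ independent constraints at each position $c$. Each draws its variables independently and uniformly from $W_c$. This is the periodic chain of \cite{HMU}. We write $\sat(\sigma)$ for the fraction of constraints that $\sigma$ satisfies.

The ring has no boundary, so the algorithm makes its own \emph{seed}. It sets every spin in the blocks $\cA=\{L-w+1,\dots,L\}$ to $+1$. This costs the factor $1-w/L$ in our result.

\section{State evolution and potential formulation}\label{sec:se}
As its neighbours commit to their values, a spin sees its local field evolve like a Brownian motion. An algorithm must specify how the spin responds.

\subsection{State evolution}
Let $(B_s)_{0\le s\le S}$ be a standard Brownian motion.

\begin{definition}[Rule]
A rule is a random variable $X=F(\omega,B_{r_1},\dots,B_{r_d})\in[-1,1]$. Here $\omega$ takes finitely many values and is independent of $B$, and $F$ has bounded continuous first and second derivatives in its last $d$ arguments. We set
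\[
M_s=\E[X\mid\omega,(B_r)_{r\le s}],\qquad \Gamma(s)=\E M_s^2,\qquad e(X)=\E[XB_S].
\]
\end{definition}

The function $\Gamma$ is continuous and nondecreasing, with values in $[0,1]$. We can \emph{mix} two rules by including in $\omega$ a coin that selects one of them. Both $\Gamma$ and $e$ are affine under mixing. They also make sense for any $[-1,1]$-valued function of $B$. Such a function is an $L^2$ limit of rules, by martingale convergence and mollification, and along this limit $e$ converges and $\Gamma$ converges uniformly.

\begin{definition}[Coupled SE]
Let $q^0_z=1$ for $z\in\cA$ and $q^0_z=0$ otherwise, and let $s_z^0=0$. For $t\ge0$,
\begin{equation}\label{eq:se}
s_z^{t+1}=\partial_z\Xi(q^t),\qquad q_z^{t+1}=\begin{cases}1,&z\in\cA,\\ \Gamma(s_z^{t+1}),&z\notin\cA.\end{cases}
\end{equation}
The energy after $T$ iterations is $\cE_T=L^{-1}\sum_{z\notin\cA}\E[XB_{s_z^T}]$.
\end{definition}

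The update preserves the coordinatewise order, and $q^1\ge q^0$. Hence $q^t_z\in[0,1]$ and $s_z^t\in[0,S]$ are nondecreasing in $t$.

In the algorithms, a spin of block $z$ receives only the values $\mathsf h_z^t=B_{s_z^t}$, and fills in the path between them with private Brownian bridges. Let $\zeta^t$ consist of the values of the bridge on $[s_z^{t-1},s_z^t]$ at the times $r_j$ in this interval, and include $\omega$ in $\zeta^1$. The variables $\zeta^t$ are independent of each other and of the sequence $(\mathsf h^t_z)_t$. For $z\notin\cA$ and $t\ge1$ we can write
\[
M_{s_z^t}=\phi_z^t(\zeta;\mathsf h_z^1,\dots,\mathsf h_z^t).
\]
The function $\phi^t_z$ takes values in $[-1,1]$, involves only $\zeta^1,\dots,\zeta^t$, and has uniformly bounded first and second derivatives in the $\mathsf h$ arguments. Put $\phi_z^0=0$ for $z\notin\cA$, and $\phi_z^t=1$ for $z\in\cA$ and all $t$.

Write $\mathsf m_z^t$ for the value of $\phi_z^t$. For $t\ge1$, the increment $\mathsf m_z^{t+1}-\mathsf m_z^t$ is centred given $(\zeta^u,\mathsf h_z^u)_{u\le t}$. Also $\E[\mathsf h_z^{t+1}\mathsf m_z^t]=\E[\mathsf h_z^t\mathsf m_z^t]$. Therefore
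\begin{equation}\label{eq:mart}
\E[\mathsf m_z^t\mathsf m_z^u]=q_z^{\min(t,u)},\qquad
L\,\cE_T=\sum_z\E[\mathsf h_z^T\mathsf m_z^T]=\sum_z\sum_{t=0}^{T-1}\E\big[\mathsf h_z^{t+1}(\mathsf m_z^{t+1}-\mathsf m_z^t)\big].
\end{equation}

\begin{definition}[Threshold of the coupled ensemble]
The algorithmic threshold is $E_{\rm c}=\liminf_{w\to\infty}\liminf_{L\to\infty}\sup_{X,T}\cE_T$.
\end{definition}

\subsection{Potential formulation}
Without coupling or seed, SE is the scalar recursion $q\mapsto\Gamma(\xi'(q))$. Started from $0$, it stops at its first fixed point. To reach $1$ it needs $\Gamma(\xi'(q))>q$ for every $q<1$. This is in essence the restriction that leads to $\mathsf{ALG}$ in \cite{AMS}.

\begin{definition}[Potential]
The potential of a rule $X$ is
\[
U_X(q)=\int_q^1\xi''(u)\big(\Gamma(\xi'(u))-u\big)\,du,\qquad q\in[0,1].
\]
\end{definition}

Fixed points of the scalar recursion are stationary points of $U_X$. Since $U_X(1)=0$, the condition $U_X\ge0$ says that the state $q=1$ is a global minimizer. The constant rule $X=1$ has $e(1)=0$ and potential
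\[
U_1(q)=\int_q^1\xi''(u)(1-u)\,du,
\]
which is nonincreasing, and positive for $q<1$.

\begin{definition}[Potential threshold]
The potential threshold is
\[
E_{\rm pot}=\lim_{\delta\downarrow0}\ \sup\{e(X):X\text{ is a rule with }U_X\ge-\delta\text{ on }[0,1]\}.
\]
\end{definition}

\subsection{Connection with the Parisi formula}\label{sec:parisi}
\begin{lemma}\label{lem:control}
For every $\mu$ there is a $\{\pm1\}$-valued function $X$ of $B$ with $\mathcal P(\mu)\le e(X)+\frac12\int U_X\,d\mu$.
\end{lemma}
\begin{IEEEproof}
The Cole--Hopf formula, on each interval where $\gamma$ is constant, shows that $|\partial_x\Phi|\le1$ and that $\partial_x^2\Phi$ is bounded on $[0,S']\times\R$ for each $S'<S$. So the equation
\[
dY_s=\gamma(s)a_s\,ds+dB_s,\qquad a_s=\partial_x\Phi(s,Y_s),\qquad Y_0=0,
\]
has a strong solution, which extends continuously to $s=S$. By It\^o's formula and \eqref{eq:pde},
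\[
\Phi(0,0)=\E|Y_S|-\frac12\int_0^S\gamma(s)\,\E a_s^2\,ds .
\]
Take $X=\operatorname{sign}(Y_S)$, so that $\E|Y_S|=e(X)+\int_0^S\gamma(s)\E[M_sa_s]\,ds$. Since $M_sa_s-a_s^2/2\le M_s^2/2$, we get $\Phi(0,0)\le e(X)+\frac12\int_0^S\gamma\Gamma\,ds$. Substituting $s=\xi'(u)$ gives
\[
\mathcal P(\mu)\le e(X)+\frac12\int_0^1\mu([0,u])\,\xi''(u)\big(\Gamma(\xi'(u))-u\big)\,du .
\]
By Fubini's theorem the last integral equals $\int U_X\,d\mu$.
\end{IEEEproof}

\begin{lemma}\label{lem:dual}
The potential threshold satisfies $E_{\rm pot}\ge\sP$.
\end{lemma}
\begin{IEEEproof}
Fix $\delta>0$. Every $U_X$ is $\xi''(1)$-Lipschitz. So there is a finite set $D\subset[0,1]$ such that $U_X\ge-\delta$ on $D$ implies $U_X\ge-2\delta$ on $[0,1]$. As $X$ ranges over the rules, the vectors $\big(e(X)-\sP,(U_X(q))_{q\in D}\big)$ form a convex set, by mixing. It suffices to show that this set meets $(-\delta,\infty)^{1+|D|}$.

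If it does not, a separating hyperplane gives a probability vector $(\lambda_*,(\lambda_q)_{q\in D})$ with
\[
\lambda_*(e(X)-\sP)+\sum_{q\in D}\lambda_qU_X(q)\le-\delta
\]
for every rule. By approximation, this holds for every $[-1,1]$-valued function of $B$. Since $U_1\ge0$, we must have $\lambda_*>0$. Lemma~\ref{lem:control}, for the measure $\mu$ with mass $2\lambda_q/\lambda_*$ at each $q\in D$, now gives $\mathcal P(\mu)\le\sP-\delta/\lambda_*$. This contradicts the definition of $\sP$.
\end{IEEEproof}

\section{Properties of the coupled system}\label{sec:prop}
\subsection{The optimum}
Coupling does not change the optimum. The arguments are standard \cite{FT,HMU,DMS}, and we give them for our ensembles.

\begin{lemma}\label{lem:opt}
(i) $\max_\sigma H(\sigma)/(LN)\to\sP$ in probability. (ii) There is $C=C(f)$ such that, for every $\alpha\ge1$, w.h.p.
\[
\big|\max_\sigma\sat(\sigma)-\hat f(\emptyset)-\sP\alpha^{-1/2}\big|\le C\alpha^{-2/3}.
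\]
\end{lemma}
\begin{IEEEproof}
(i) We use Talagrand's positivity principle \cite[Ch.~3]{panchenko}, \cite{positivity}. It provides random functions $\psi_N$ on $\{\pm1\}^N$, with $\E\max|\psi_N|=o(N)$, such that for every $\varepsilon>0$,
\[
\sup_\nu\ \E\,\nu_\psi^{\otimes2}\{\langle\sigma,\tau\rangle\le-\varepsilon N\}\to0 .
\]
The supremum is over probability measures $\nu$ on $\{\pm1\}^N$, and $\nu_\psi\propto e^{\psi_N}\nu$.

For $R\in[0,1]^L$, convexity of $\xi$ gives
\[
L\,\xi\Big(\frac1L\sum_zR_z\Big)\le\Xi(R)\le\sum_z\xi(R_z),
\]
with equality at $R=(1,\dots,1)$. Multiplied by $N$, these are the covariances of $H^{\rm u}_{LN}$, of $H$, and of a sum of $L$ independent copies of $H_N^{\rm u}$. Let $H_0,H_1$ be two consecutive processes in this list, taken independent, with covariances $K_0,K_1$. For $\beta>0$, consider the Gibbs measure $\langle\cdot\rangle_\theta$ with weights
\[
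\exp\Big(\beta\sqrt{1-\theta}\,H_0(\sigma)+\beta\sqrt\theta\,H_1(\sigma)+\sum_z\psi_N^z(\sigma_z)\Big),
\]
where the $\psi^z_N$ are independent copies of $\psi_N$. By Gaussian integration by parts, the expected logarithm of the partition function has $\theta$-derivative $-\frac{\beta^2}2\E\langle K_1-K_0\rangle_\theta$, evaluated on two replicas.

Apply the positivity principle to the marginal of block $z$, conditionally on all randomness except $\psi_N^z$. It shows that each event $R_z\le-\varepsilon$ has vanishing probability, uniformly in $\theta$. So the derivative is at most $o(N)$. Letting $N\to\infty$ and then $\beta\to\infty$ gives $\E\max H_1\le\E\max H_0+o(N)$. Now \eqref{eq:parisi} gives $\E\max H/(LN)\to\sP$, and Gaussian concentration proves (i).

(ii) The functions $Y_a=f_a-\hat f(\emptyset)$ of $\sigma$ are independent, bounded and centred. For a constraint at position $c$, the covariance of $Y_a$ is $\xi(\bar R_c)$. In the expression
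\[
\beta^{-1}\E\log\sum_\sigma\exp\Big(\beta\alpha^{-1/2}\sum_aY_a(\sigma)\Big),\qquad \beta=\alpha^{1/6},
\]
replace the $Y_a$ one at a time by Gaussian processes with the same covariances. Each step compares two values of $\beta^{-1}\E\log\langle e^{\beta\theta Y}\rangle$ at $\theta=\alpha^{-1/2}$, where the average $\langle\cdot\rangle$ is independent of $Y$. The Taylor expansions in $\theta$ agree to second order. The third derivative is at most
\[
8\beta^2\,\E\big[\langle|Y|^3e^{\beta\theta Y}\rangle\langle e^{-\beta\theta Y}\rangle\big]=O(\beta^2)
\]
in absolute value, because $\beta\theta\le1$. The total error is therefore $O(LN\beta^2\alpha^{-1/2})$. Passing to maxima costs $O(LN/\beta)$. Both errors are $O(LN\alpha^{-1/6})$. The Gaussian process obtained at the end is $(1+o(1))H$, so (ii) holds in expectation by (i). The bounded differences inequality completes the proof.
\end{IEEEproof}

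\subsection{State evolution tracks the spin glass algorithm}
Fix a rule and a number $T$ of iterations. Give each spin $i$ an independent copy $\zeta_i$ of the private randomness of its block. Let $h^0=0$, and let $x^0=m^0$ be $1$ on the seed and $0$ elsewhere. Let
\[
V^t=\bigoplus_z\operatorname{span}(x_z^0,\dots,x_z^t)\subset\R^{LN},
\]
and let $\Pi_t$ be the orthogonal projection onto $(V^t)^\perp$. The iteration is
\begin{align}
h^{t+1}&=h^t+\Pi_t\big(\nabla H(x^t)-\nabla H(x^{t-1})\big),\label{eq:h}\\
m_i^{t+1}&=\phi_z^{t+1}(\zeta_i;h_i^1,\dots,h_i^{t+1})\qquad\text{for $i$ in block $z$},\label{eq:m}\\
x^{t+1}&=x^t+\Pi_t(m^{t+1}-m^t),\label{eq:x}
\end{align}
with the term $\nabla H(x^{-1})$ omitted. The output consists of conditionally independent spins $\sigma_i\in\{\pm1\}$ with means $m_i^T$. The functions $\phi_z^t$ do not depend on $N$. Counting their evaluations as unit cost, the algorithm uses $T$ gradients and $O(N)$ further operations.

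\begin{lemma}\label{lem:dense}
The output satisfies $H(\sigma)/(LN)\to\cE_T$ in probability.
\end{lemma}
\begin{IEEEproof}
For the analysis, set $m^{T+1}=\sigma$ and define $h^{T+1}$ and $x^{T+1}$ by \eqref{eq:h} and \eqref{eq:x}. Put $\hat q^t=R(x^t,x^t)$, $\hat s_z^{t+1}=\partial_z\Xi(\hat q^t)$ and $\hat s_z^0=0$.

\emph{Step 1: conditioning.} Let $V=\bigoplus_zV_z$ be a deterministic subspace. In each block, choose an orthonormal basis extending one of $V_z$. In these coordinates the covariance $N\Xi(R(x,y))$ is a polynomial in the products $x_iy_i$. Hence the coefficients of distinct monomials of $H$ are independent centred Gaussians. Knowing $H$ and $\nabla H$ on $V$ amounts to knowing the monomials of degree at most one in the coordinates of $V^\perp$. The remaining monomials are independent of these, and their sum is
\[
H_V(x+y)=H(x+y)-H(x)-\langle\nabla H(x),y\rangle,\qquad x\in V,\ y\in V^\perp .
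\]

Let $\cG_0$ be trivial. Let $\cG_{t+1}$ be generated by $\cG_t$, the private randomness of round $t+1$, and the restrictions of $H$ and $\nabla H$ to $V^t$. Then $x^t$ and $V^t$ are $\cG_t$-measurable. We claim that, given $\cG_{t+1}$, the polynomial $H_{V^t}$ has the law it would have if $V^t$ were deterministic. This follows by induction. Given $\cG_t$, choose bases adapted to $V^{t-1}\subset V^t$. Passing to $\cG_{t+1}$ then reveals a fixed set of the remaining independent coefficients.

We draw two consequences. First, $\nabla H(x^t)-h^{t+1}\in V^t$ by \eqref{eq:h}, while $x^{t+1}-x^t\perp V^t$. Thus
\begin{equation}\label{eq:energy}
H(x^{t+1})-H(x^t)=\langle h^{t+1},x^{t+1}-x^t\rangle+H_{V^t}(x^{t+1}).
\end{equation}
Given $\cG_{t+1}$, the last term is a centred Gaussian of variance at most $N\Xi(\hat q^{t+1})$.

Second, let $b\perp V^t$ be a basis vector in block $z$, with $t\ge1$. The projection of $x^t$ onto $V^{t-1}$ is $x^{t-1}$. So every monomial contributing to $\partial_bH(x^t)-\partial_bH(x^{t-1})$ contains both the coordinate $b$ and a coordinate of $V^t\cap(V^{t-1})^\perp$. Such monomials belong to $H_{V^{t-1}}$. For deterministic $V$, the processes $(\partial_bH(x))_{x\in V}$ are independent for distinct basis vectors $b\perp V$, with covariances $\partial_z\Xi(R(x,y))$. Since $R(x^t,x^{t-1})=\hat q^{t-1}$, we conclude that
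\begin{equation}\label{eq:field}
h_z^{t+1}-h_z^t=(\hat s_z^{t+1}-\hat s_z^t)^{1/2}\,(\Pi_tg^{t+1})_z,
\end{equation}
where $g^{t+1}$ is a standard Gaussian vector independent of $\cG_t$. The same covariance formula gives \eqref{eq:field} for $t=0$. Components of $g^{t+1}$ not determined by \eqref{eq:field} are drawn independently and added to $\cG_{t+1}$. The vectors $g^t$ and the private variables are then all independent.

\emph{Step 2: comparison with SE.} Define $\tilde h^0=0$ and
\[
\tilde h_z^{t+1}=\tilde h_z^t+(s_z^{t+1}-s_z^t)^{1/2}g_z^{t+1}.
\]
Define $\tilde m^t$ from $\tilde h$ as in \eqref{eq:m}, with $\tilde m^0=m^0$. The coordinates of $(\tilde h,\tilde m)$ in block $z$ are independent copies of $(\mathsf h_z,\mathsf m_z)$. Write $x\simeq y$ if $\|x-y\|=o_P(\sqrt N)$. We show by induction on $t\le T$ that
\[
h^t\simeq\tilde h^t,\qquad x^t\simeq m^t\simeq\tilde m^t .
\]

Assume this up to time $t$. By \eqref{eq:mart} and the law of large numbers, $\hat s^u\to s^u$ in probability for $u\le t+1$. The subspace $V^t$ is $\cG_t$-measurable and has bounded dimension, so the projection of $g^{t+1}$ onto it has norm $O_P(1)$. Hence \eqref{eq:field} gives $h^{t+1}\simeq\tilde h^{t+1}$. This part also applies to $t=T$.

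For $t<T$, the Lipschitz property of $\phi_z^{t+1}$ gives $m^{t+1}\simeq\tilde m^{t+1}$. If $t\ge1$, then given $\cG_t$ the coordinates of $\tilde m^{t+1}-\tilde m^t$ are independent, centred and bounded. So its projection onto $V^t$ has norm $O_P(1)$. If $t=0$, this projection vanishes, because $V^0$ is supported on the seed. In both cases \eqref{eq:x} gives $x^{t+1}\simeq m^{t+1}$.

\emph{Step 3: the energy.} Given everything except the rounding coins, $\sigma-m^T$ has independent, centred and bounded coordinates. Hence $x^{T+1}\simeq\sigma$ and $\langle h^{T+1},x^{T+1}-x^T\rangle=o_P(N)$. Also $H(x^0)=O_P(\sqrt N)$. Summing \eqref{eq:energy} over $0\le t\le T$ and using \eqref{eq:mart}, we obtain
\[
H(x^{T+1})=\sum_{t=0}^{T-1}\langle\tilde h^{t+1},\tilde m^{t+1}-\tilde m^t\rangle+o_P(N)=LN\cE_T+o_P(N).
\]
Finally, a standard Gaussian tensor of fixed order and dimension $O(N)$ has injective norm $O_P(\sqrt N)$, by a union bound over a net. So $\|\nabla H\|=O_P(\sqrt N)$ uniformly on the ball of radius $2\sqrt{LN}$, and $H(\sigma)=H(x^{T+1})+o_P(N)$.
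\end{IEEEproof}

\subsection{State evolution tracks the CSP algorithm}
For the CSP we pass messages along the edges between variables $v$ and constraints $a$. For $v$ in block $z$, let $m^0_{v\to a}=\phi_z^0$ and
\begin{gather*}
y^{t+1}_{a\to v}=\partial_vf_a\big((m^t_{v'\to a})_{v'\in a}\big),\qquad
h^{t+1}_{v\to a}=\alpha^{-1/2}\sum_{b\ni v,\ b\ne a}y^{t+1}_{b\to v},\\
m^{t+1}_{v\to a}=\phi_z^{t+1}(\zeta_v;h^1_{v\to a},\dots,h^{t+1}_{v\to a}).
\end{gather*}
Since $f_a$ is multilinear, $y^{t+1}_{a\to v}$ does not involve $m^t_{v\to a}$. Define $m_v$ like $m^T_{v\to a}$, but with the sums running over all $b\ni v$. The output consists of conditionally independent spins $\sigma_v$ with means $m_v$. The algorithm takes $O(N)$ operations.

\begin{lemma}\label{lem:sparse}
As $N\to\infty$, $\sat(\sigma)$ converges in probability to a constant. As $\alpha\to\infty$, this constant equals $\hat f(\emptyset)+(\cE_T+o(1))\alpha^{-1/2}$.
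\end{lemma}
\begin{IEEEproof}
The neighbourhoods of two random constraints converge to independent Poisson trees. In such a tree, a variable of block $z$ has $\mathrm{Poisson}(\alpha/w)$ child constraints for each window containing $z$ and each of the $k$ slots it can occupy. The children of a constraint at position $c$ lie in independent uniform blocks of $W_c$. The algorithm has bounded depth, so $\sat(\sigma)$ converges in probability to the value of $\E f_a(\sigma)$ at the root. We compute this value.

On the tree, the message trajectories entering a constraint at position $c$ are i.i.d.\ and independent of its signs. Let $Q_z^{t,u}=\E[m^t_{v\to a}m^u_{v\to a}]$ for $v$ in block $z$. For a constraint at position $c$ with variables $v_1,\dots,v_k$, averaging over its signs gives $\E y^{t+1}_{a\to v_i}=0$ and
\begin{equation}\label{eq:cov}
\sum_{i=1}^k\E\big[y^{t+1}_{a\to v_i}y^{u+1}_{a\to v_i}\big]=\sum_{J\neq\emptyset}|J|\hat f(J)^2(\bar Q_c^{t,u})^{|J|-1}=\xi'(\bar Q_c^{t,u}).
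\end{equation}
Thus $(h^{t+1}_{v\to a})_t$ is a centred compound Poisson vector, independent of $\zeta_v$, with jumps of size $O(\alpha^{-1/2})$ and covariances $\partial_z\Xi(Q^{t,u})$. Let $\alpha\to\infty$. By the central limit theorem, \eqref{eq:mart} and induction on the number of rounds, $(h^t_{v\to a})_t$ converges in law to $(\mathsf h_z^t)_t$, and $Q^{t,u}\to q^{\min(t,u)}$.

By multilinearity, $\E f_a(\sigma)=\E f_a(m_{v_1},\dots,m_{v_k})$. The fields defining $m_{v_i}$ are $h^t_{v_i\to a}+\alpha^{-1/2}y^t_{a\to v_i}$. Write $z_i$ for the block of $v_i$ and $\partial_t$ for the derivative in the $t$-th field. Taylor's formula gives
\[
f_a(m_{v_1},\dots,m_{v_k})=f_a\big((m^T_{v_i\to a})_i\big)+\alpha^{-1/2}\sum_{i=1}^k\sum_{t=1}^Ty^{T+1}_{a\to v_i}\,y^t_{a\to v_i}\,\partial_t\phi^T_{z_i}(\zeta_{v_i};h_{v_i\to a})+O(\alpha^{-1}).
\]
The first term has mean $\hat f(\emptyset)$. Given the position $c$, the factor $\partial_t\phi^T_{z_i}$ is independent of the messages $y_{a\to v_i}$. By \eqref{eq:cov}, the mean of the double sum converges to
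\[
\frac1L\sum_c\sum_{t=1}^T\xi'(\bar q_c^{\,t-1})\,\frac1w\sum_{z\in W_c}\E\,\partial_t\phi_z^T=\frac1L\sum_z\sum_{t=1}^Ts_z^t\,\E\,\partial_t\phi_z^T=\frac1L\sum_z\E[\mathsf h_z^T\mathsf m_z^T].
\]
The last step is Gaussian integration by parts, since $\E[\mathsf h_z^T\mathsf h_z^t]=s_z^t$. By \eqref{eq:mart} the result is $\cE_T$.
\end{IEEEproof}

\section{Proof of threshold saturation}\label{sec:proof}
It remains to show that the wave started by the seed crosses the ring.

\subsection{Reduction to a monotone profile}
The \emph{one-sided system} is the recursion \eqref{eq:se} on $z\in\mathbb Z$ with seed $\{z\le0\}$, where $\partial_z\Xi$ is given by the last expression in \eqref{eq:Xi}.

\begin{lemma}\label{lem:onesided}
The one-sided iterates converge to a profile $(q_z)_{z\in\mathbb Z}$ that is nonincreasing in $z$. With $s_z=\partial_z\Xi(q)$, it satisfies $q_z\ge\Gamma(s_z)$ for every $z$. If $q_\infty=\lim_{z\to\infty}q_z$, then the iterates on the ring satisfy $\lim_tq_z^t\ge q_\infty$ in every block.
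\end{lemma}
\begin{IEEEproof}
The iterates are bounded and nondecreasing in time, so they converge. The update maps nonincreasing profiles to nonincreasing profiles. By continuity, $q_z=\Gamma(s_z)$ for $z\ge1$, while $q_z=1\ge\Gamma(s_z)$ for $z\le0$.

The update at $z\in\{1,\dots,L-w\}$ involves only positions in $\{2-w,\dots,L-1\}$. Those outside $\{1,\dots,L-w\}$ are seed blocks of the ring, where its profile equals $1$. By induction on time, the ring profile dominates the one-sided profile on $\{1,\dots,L-w\}$.
\end{IEEEproof}

\subsection{Change of the potential under a shift}
\begin{lemma}\label{lem:shift}
For every rule, $U_X(q_\infty)\le(k/w)\,U_1(q_\infty)$.
\end{lemma}
\begin{IEEEproof}
Compare the profile with its shift by one block. The differences $\Delta q_z=q_z-q_{z+1}$ and $\Delta s_z=s_z-s_{z+1}$ are nonnegative. Far to the left, $(q_z,s_z)=(1,S)$. As $z\to\infty$, $s_z$ tends to $s_\infty=\xi'(q_\infty)$. Integration by parts gives
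\begin{equation}\label{eq:U}
U_X(q_\infty)=\int_{s_\infty}^S\Gamma(s)\,ds+\big(\xi(1)-\xi(q_\infty)\big)-\big(S-q_\infty s_\infty\big).
\end{equation}
We telescope each term along the profile. Since $\Gamma$ is nondecreasing and $\Gamma(s_z)\le q_z$,
\[
\int_{s_\infty}^S\Gamma(s)\,ds\le\sum_zq_z\Delta s_z .
\]
By convexity of $\xi$ on $[0,1]$ and \eqref{eq:Xi},
\[
\xi(1)-\xi(q_\infty)\le\sum_c\xi'(\bar q_c)(\bar q_c-\bar q_{c+1})=\sum_zs_z\Delta q_z .
\]
Finally,
\[
S-q_\infty s_\infty=\sum_z(q_zs_z-q_{z+1}s_{z+1})=\sum_z\big(q_z\Delta s_z+s_z\Delta q_z-\Delta q_z\Delta s_z\big).
\]
The first order terms cancel in \eqref{eq:U}, and we are left with $U_X(q_\infty)\le\sum_z\Delta q_z\Delta s_z$. Averaging over the window makes $s_z$ vary slowly:
\[
\Delta s_z=\frac{\xi'(\bar q_{z-w+1})-\xi'(\bar q_{z+1})}w\le\frac{S-s_\infty}w .
\]
Hence $U_X(q_\infty)\le(1-q_\infty)(S-s_\infty)/w$.

To finish, put $\rho(v)=\xi''(q_\infty+(1-q_\infty)v)$. This polynomial has nonnegative coefficients and degree at most $k-2$. Since $\int_0^1v^jdv=(j+2)\int_0^1(1-v)v^jdv$, we have
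\[
(1-q_\infty)(S-s_\infty)=(1-q_\infty)^2\int_0^1\rho(v)\,dv\le k(1-q_\infty)^2\int_0^1(1-v)\rho(v)\,dv=k\,U_1(q_\infty).
\]
\end{IEEEproof}

\begin{theorem}\label{thm:main}
Let $k<w<L$ and $\varepsilon>0$, and put $\kappa=(1-k/w)(1-w/L)$. There are a rule $X$ and a number $T$ of iterations, depending only on $\xi,w,L,\varepsilon$, such that the following hold.

(i) For the coupled spin glass, the output $\sigma$ satisfies w.h.p.
\[
\frac{H(\sigma)}{LN}\ge\kappa\sP-\varepsilon,\qquad\text{while}\qquad\max_\tau\frac{H(\tau)}{LN}\le\sP+\varepsilon .
\]

(ii) For the coupled CSP at any sufficiently large fixed density $\alpha$, the output $\sigma$ satisfies w.h.p.
\[
\sat(\sigma)\ge\hat f(\emptyset)+\frac{\kappa\sP-\varepsilon}{\sqrt\alpha},\qquad\text{while}\qquad\max_\tau\sat(\tau)\le\hat f(\emptyset)+\frac{\sP+\varepsilon}{\sqrt\alpha}.
\]
\end{theorem}
\begin{IEEEproof}
Fix $\theta\in(k/w,1)$, $\eta\in(0,1)$ and $0<\delta<(\theta-k/w)U_1(1-\eta)$. Take a rule $X'$ with $e(X')\ge E_{\rm pot}-\delta$ and $U_{X'}\ge-\delta$. Let $X$ be the mixture that uses the constant rule with probability $\theta$ and $X'$ otherwise. For $q\le1-\eta$,
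\[
U_X(q)\ge\theta\,U_1(q)-\delta>(k/w)\,U_1(q).
\]
Lemma~\ref{lem:shift} therefore forces $q_\infty>1-\eta$. By Lemma~\ref{lem:onesided}, there is a $T$ with $q_z^{T-1}\ge1-\eta$ in all $L$ blocks, and then $s_z^T\ge\xi'(1-\eta)$. Since $|X|\le1$, we have $\E[XB_s]\ge e(X)-\sqrt{S-s}$. Thus
\[
\cE_T\ge\Big(1-\frac wL\Big)\Big((1-\theta)(E_{\rm pot}-\delta)-\sqrt{S-\xi'(1-\eta)}\Big).
\]
Letting $\delta\to0$, then $\eta\to0$ and $\theta\to k/w$, gives
\begin{equation}\label{eq:final}
\sup_{X,T}\cE_T\ge\kappa E_{\rm pot}.
\end{equation}
By Lemma~\ref{lem:dual} we can choose $X$ and $T$ with $\cE_T>\kappa\sP-\varepsilon/2$. The lower bounds in (i) and (ii) follow from Lemmas~\ref{lem:dense} and~\ref{lem:sparse}, and the upper bounds from Lemma~\ref{lem:opt}.
\end{IEEEproof}

\begin{corollary}\label{cor:main}
The algorithmic threshold of the coupled ensemble, the potential threshold and the ground state energy coincide: $E_{\rm c}=E_{\rm pot}=\sP$.
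\end{corollary}
\begin{IEEEproof}
By \eqref{eq:final} and Lemma~\ref{lem:dual}, $E_{\rm c}\ge E_{\rm pot}\ge\sP$. By Lemmas~\ref{lem:opt} and~\ref{lem:dense}, $\cE_T\le\sP$ for every rule and every $T$, so $E_{\rm c}\le\sP$.
\end{IEEEproof}

Whenever $\mathsf{ALG}<\sP$, the theorem surpasses $\mathsf{ALG}$ at finite $w$ and $L$, as soon as $\kappa>\mathsf{ALG}/\sP$. A relative error $\varepsilon$ needs only $w=O(k/\varepsilon)$ and $L=O(k/\varepsilon^2)$. These bounds depend on the model through its degree alone.

\end{document}
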